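\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ddc}{dd^c}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{\bf Bergman kernel functions and Fekete points on transcendental submanifolds}
\author{Claude}
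\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Bergman measures and the Fekete points of polynomials equidistribute on almost every analytic submanifold of dimension $m<n$ in $\C^n$, for instance on the graph of a random power series over an interval. These sets are pluripolar and Zariski dense, so they have no equilibrium measure in the usual sense. The limit is a Monge-Amp\`ere measure determined by the domain on which the parametrization is holomorphic. We also find the exact exponential rates of the transcendence measure and of the Vandermonde determinants. Applications include the sharp growth of Bergman kernel functions on such totally real submanifolds, and the distribution of zeros of random polynomials.
\end{abstract}

\noindent\textbf{\textit{Keywords:}} Bergman kernel function, Fekete points, totally real submanifolds, transcendence measure, relative capacity, random polynomial.

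\noindent\textbf{\textit{Mathematics Subject Classification 2020:}} 32U15, 32U20, 32A25, 41A17, 60G15.

\tableofcontents

\section{Introduction}

Let $E$ be a compact subset of $\C^n$ and $\mu$ a probability measure on $E$. Let $\cP_k$ be the space of polynomials of degree at most $k$ on $\C^n$, and $d_k:=\dim\cP_k$. The \emph{Bergman kernel function} of $\mu$ is $B_k:=\sum_j|p_j|^2$, where $(p_j)$ is an orthonormal basis of the image of $\cP_k$ in $L^2(\mu)$. Its inverse is the Christoffel function.

Suppose that $E$ is not pluripolar. By a theorem of Berman, Boucksom and Witt Nystr\"om \cite{BBW}, the Fekete points of $E$ equidistribute towards its equilibrium measure, and $d_k^{-1}B_k\mu$ has the same limit when $\mu$ is a Bernstein-Markov measure. For a smooth volume form on a closed totally real submanifold of the maximal dimension $n$, Marinescu and Vu \cite{MV} proved the sharp bound $B_k\le Ck^n$. They obtained polynomial bounds on all piecewise-smooth generic submanifolds, and applied them to zeros of random polynomials. Submanifolds of dimension $m<n$ can be treated when they are algebraic, by working in their Zariski closure \cite{BBW,BO}.

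Most real analytic submanifolds of dimension $m<n$, however, are Zariski dense, and all of them are pluripolar. The simplest example is a transcendental analytic arc in $\R^2$. The regularized extremal function of such a set is identically infinite and its transfinite diameter is zero. Thus the theory above does not even provide a candidate for the limit of the Fekete points. We show that for almost every such submanifold the limit exists, and we identify it.

Fix $1\le m<n$. Let $X$ be a Stein manifold of dimension $m$ with a continuous plurisubharmonic (psh) exhaustion function $\rho$. Assume that $\Omega:=\{\rho<0\}$ is nonempty and connected. Balls, polydiscs and Grauert tubes are examples. We study the sets $E=F(K)$, where
$$F:\Omega\to\C^n$$
is holomorphic and $K$ is a compact non-pluripolar subset of $\Omega$. Every compact connected real analytic totally real submanifold of dimension $m$ in $\C^n$ has this form. We put $\ddc:=\frac i\pi\partial\bar\partial$, and denote the Bedford-Taylor capacity by
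$$\Capa(S):=\sup\Big\{\int_S(\ddc u)^m:\ u\in\PSH(\Omega),\ -1\le u\le0\Big\}.$$

The role usually played by the degree $k$ is taken by the much larger number
$$\ell_k:=(m!\,d_k)^{1/m}\asymp k^{n/m}.$$
For $p\in\cP_k$, let $\|p\|$ be the Euclidean norm of its vector of coefficients. Given a real continuous weight $Q$ on $K$, define
$$\|p\|_{K,Q}:=\sup_K|p\circ F|e^{-\ell_kQ},\qquad E_k(K,Q):=\sup\big\{\|p\|:\ p\in\cP_k,\ \|p\|_{K,Q}\le1\big\}.$$
We omit $Q$ from the notation when $Q\equiv0$. Up to the choice of a norm on $\cP_k$, the number $E_k(K)$ is the \emph{transcendence measure} of Coman and Poletsky \cite{CP1,CP2}. A dimension count gives $\log E_k(K)\ge(\Capa(K)^{-1/m}-o(1))\ell_k$ for every $F$. This is the counterpart of Dirichlet's theorem in Diophantine approximation.

\begin{definition}
The map $F$ is called typical if, for every compact non-pluripolar set $K\subset\Omega$,
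$$\lim_{k\to\infty}\ell_k^{-1}\log E_k(K)=\Capa(K)^{-1/m}.$$
\end{definition}

Let $\cH$ be a Hilbert space which is continuously included in $\cO(\Omega)$ and contains every function holomorphic near $\overline\Omega$. One can take a Bergman space of $\Omega$, or the Hardy space of a ball. Let $(\varphi_j)$ be an orthonormal basis of $\cH$. By a \emph{Gaussian map} to $\C^N$ we mean the series $\sum_j\xi_j\varphi_j$, where the $\xi_j$ are independent standard Gaussian vectors, all in $\C^N$ or all in $\R^N$. Here is our first main result.

\begin{theorem}\label{th-typical}
(i) A Gaussian map to $\C^n$ is almost surely typical.

(ii) If $X=\C^m$ and $f$ is a Gaussian map to $\C^{n-m}$, then $z\mapsto(z,f(z))$ is almost surely typical.

(iii) Let $F_0:\Omega\to\C^n$ be any holomorphic map, and let $F_1$ be typical. Then $F_0+tF_1$ is typical for all $t\in\C$ outside a polar set.
\end{theorem}

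We now describe the limit. For $s\in\R$ consider the envelope
\begin{equation}\label{eq-V}
\Big(\sup\big\{u\in\PSH(\Omega):\ u\le Q\text{ on }K,\ u\le s\text{ on }\Omega\big\}\Big)^*.
\end{equation}
There is exactly one value $s=c(K,Q)$ for which its Monge-Amp\`ere measure has mass one (Lemma \ref{le-mass}). We denote the corresponding envelope by $V_{K,Q}$ and put $\mu_{K,Q}:=(\ddc V_{K,Q})^m$. This is a probability measure on $K$. In the unweighted case $c(K)=\Capa(K)^{-1/m}$, and $\mu_K$ is the normalized equilibrium measure of the condenser $(K,\Omega)$.

Let $(\mu_k)$ be a sequence of probability measures on $K$, possibly constant. We call it \emph{Bernstein-Markov} for $(K,Q)$ if
$$\|p\|_{K,Q}^2\le e^{o(\ell_k)}\int_K|p\circ F|^2e^{-2\ell_kQ}d\mu_k$$
uniformly in $p\in\cP_k$. For typical $F$, the usual mass-density condition on a regular set implies this property (Lemma \ref{le-BM}). Take a basis $(p_j)$ of $\cP_k$ which is orthonormal for the last integral, and put
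$$\tilde B_k:=\sum_j|p_j\circ F|^2\ \text{ on }\Omega,\qquad B_k:=\tilde B_ke^{-2\ell_kQ}\ \text{ on }K.$$
A \emph{Fekete configuration} of order $k$ is a point $(x_i)\in K^{d_k}$ maximizing
$$\big|\det\big(F(x_i)^\alpha\big)_{1\le i\le d_k,\,|\alpha|\le k}\big|\,e^{-\ell_k\sum_iQ(x_i)}.$$
When $Q\equiv0$, the $F(x_i)$ are the ordinary Fekete points of $F(K)\subset\C^n$. Our second main result extends the theorem of \cite{BBW} to these pluripolar sets.

\begin{theorem}\label{th-equi}
Let $F$ be typical. Then for every $(K,Q)$ and every Bernstein-Markov sequence $(\mu_k)$, we have
$$d_k^{-1}B_k\mu_k\to\mu_{K,Q}\quad\text{weakly.}$$
For every sequence of Fekete configurations, $d_k^{-1}\sum_i\delta_{x_i}$ also converges weakly to $\mu_{K,Q}$.
\end{theorem}

For example, let $f(z)=\sum_{j\geq 0}\xi_jz^j$ have independent standard real Gaussian coefficients, and let $0<a<1$. Almost surely, the abscissas of the Fekete points of the arc $\{(t,f(t)):|t|\le a\}\subset\R^2$ equidistribute with respect to the Green equilibrium measure
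$$\frac{C_a\,dt}{\sqrt{(a^2-t^2)(1-a^2t^2)}}\,\cdot$$
So the Fekete points of the arc detect the radius of convergence of $f$.

We can also determine the quantity that replaces the transfinite diameter. For $S\Subset\Omega$ put
$$D_k(S)=D_k(F,S):=\sup_{x\in S^{d_k}}\big|\det(F(x_i)^\alpha)\big|.$$
Determinants of this type underlie the method of Bombieri and Pila \cite{BP}.

\begin{theorem}\label{th-det}
For every holomorphic map $F$ and every $(K,Q)$,
$$\liminf_{k\to\infty}\frac{\log E_k(K,Q)}{\ell_k}\ge c(K,Q),\qquad\limsup_{k\to\infty}\frac{\log D_k(K)}{d_k\ell_k}\le-\frac m{m+1}\Capa(K)^{-1/m}.$$
If $F$ is typical, then both limits exist and both inequalities are equalities.
\end{theorem}

Next we return to the question studied in \cite{MV}, now in dimension $m<n$.

\begin{theorem}\label{th-real}
Let $F$ be typical. Let $K\subset\Omega$ be a compact real analytic totally real submanifold of dimension $m$ without boundary. Let $\mu$ be a smooth positive volume form of mass one on $K$, and $Q\equiv0$.

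(i) We have $d_k\le\sup_KB_k\le Cd_k$ for a constant $C$ independent of $k$.

(ii) Suppose that $\Omega$ is a Grauert tube, of less than maximal radius, of a real analytic Riemannian metric on $K$, and that $\mu$ is the normalized Riemannian volume. Then $d_k^{-1}\sup_KB_k\to1$, and $d_k^{-1}B_k\to1$ in $L^q(\mu)$ for every $q<\infty$.
\end{theorem}

Thus the order of growth is $k^n$ whatever the dimension of the submanifold. The metric in (ii) need not be related to the one induced by $F$. Some hypothesis on $F$ is necessary: for a Baire generic curve, $B_k$ exceeds any prescribed sequence infinitely often (Proposition \ref{pro-baire}). We do not know an explicit typical map, and we do not obtain rates of convergence.

Earlier work on polynomials along transcendental submanifolds concerns inequalities, mainly on graphs of entire functions. Coman and Poletsky found the asymptotics of the transcendence measure and of an extremal function for the graph of $e^z$. For entire functions of finite positive order they found the order of the transcendence measure along a subsequence of degrees \cite{CP1,CP2}. See \cite{Br} for extensions, and \cite{BBLT} for tangential Markov inequalities. We know of no published equidistribution theorem of the above kind on transcendental submanifolds.

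The constant $(m!/\Capa(K))^{1/m}$ is familiar from Kolmogorov's problem on the widths of the unit ball of $H^\infty(\Omega)$. That problem was solved through the work of Zakharyuta, Nivoche \cite{Ni} and Poletsky \cite{Po}; see also \cite{BN,Fi}. The unweighted inequalities of Theorem \ref{th-det} for arbitrary $F$ essentially follow from this theory. The new point is that they are equalities for almost every $F$, for all $K$ at once.

The proof has three steps. First, we show that generic jets of $m$-dimensional submanifolds impose asymptotically independent conditions on $\cP_k$. This gives a nonzero minor, which is a polynomial with integer coefficients in the jets. Second, we realize these jets on $\Omega$ at the optimal cost, and deduce that the Vandermonde determinants of almost every $F$ are large. Third, we exclude individual polynomials that are too small on $F(K)$. The multiples of one such polynomial would fill a positive proportion of a slightly larger space $\cP_{k'}$, and would make its determinant too small.\\

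\noindent\textbf{Zeros of random polynomials.} Let $p=\sum_j\alpha_jp_j\in\cP_k$, where $(p_j)$ is the orthonormal basis above and the $\alpha_j$ are independent standard complex Gaussian variables. We describe how the hypersurface $\{p=0\}$ meets $F(\Omega)$.

\begin{theorem}\label{th-zeros}
Under the hypotheses of Theorem \ref{th-equi}, we have $(2\ell_k)^{-1}\log\tilde B_k\to V_{K,Q}$ in $L^1_{\rm loc}(\Omega)$. Moreover, almost surely,
$$\ell_k^{-1}[p\circ F=0]\to\ddc V_{K,Q}$$
in the sense of currents on $\Omega$.
\end{theorem}

For curves we obtain an asymptotically exact form of B\'ezout's theorem, valid for all polynomials.

\begin{theorem}\label{th-bezout}
Let $m=1$, let $F$ be typical, and let $S\subset\Omega$ be a nonempty compact set. The largest number of zeros of $p\circ F$ in $S$, counted with multiplicity, over all nonzero $p\in\cP_k$, is $(1+o(1))d_k$.
\end{theorem}

On the graph of a Gaussian power series this number is $(1/2+o(1))k^2$. In a similar random model, Comte and Yomdin \cite{CY} obtained the bound $O(k^8)$.

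\section{Extremal functions and a dimension estimate}

Since $k/\ell_k\to0$, for every $S\Subset\Omega$ we have
\begin{equation}\label{eq-trivial}
\sup_S|p\circ F|\le C_S^k\|p\|=e^{o(\ell_k)}\|p\|\qquad(p\in\cP_k,\ k\geq 1).
\end{equation}
From here through the proof of Theorem \ref{th-equi}, we allow $Q$ to be bounded and lower semicontinuous. This will be needed in Section \ref{sec-zeros}.

\subsection{Envelopes}

We use freely the basic results of Bedford and Taylor \cite{BT,GZ}. Let $\cE$ be the class of bounded psh functions on $\Omega$ which tend to $0$ at $\partial\Omega$ and whose Monge-Amp\`ere measure has compact support. By the comparison principle, a function in $\cE$ is determined by this measure. Also, if $u\le v$ in $\cE$, then the total mass of $u$ is at least that of $v$.

An \emph{obstacle} is a bounded lower semicontinuous function $h\le0$ with compact support in $\Omega$. Put
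$$P(h):=\big(\sup\{u\in\PSH(\Omega):u\le h\}\big)^*.$$
We have $A\rho\le h$ for some $A>0$, so $A\rho\le P(h)\le0$. The function $P(h)$ belongs to $\cE$, and $P(h)\le h$ outside a pluripolar set. By balayage, $(\ddc P(h))^m$ is carried by $\{P(h)=h\}$ and by the support of $h$.

\begin{lemma}\label{le-approx}
(i) If $h$ is continuous, then $P(h)$ is a uniform limit on $\overline\Omega$ of smooth strictly psh functions on $X$.

(ii) For any obstacle $h$ there are continuous obstacles $h_j\nearrow h$, supported in a fixed compact set, with $P(h_j)\nearrow P(h)$ outside a pluripolar set.
\end{lemma}

\begin{proof}
(i) Extend $P(h)$ by $A\rho$ outside $\Omega$. The result is psh on $X$. By \cite[Theorem 5.5]{FN}, it is the decreasing limit of smooth strictly psh functions $v_i$. Given $\epsilon>0$, Dini's theorem gives $v_i\le h+\epsilon$ on $\overline\Omega$ for large $i$. Hence $P(h)\le v_i\le P(h)+\epsilon$.

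(ii) Take $h_j(z):=\inf_w(h(w)+j\dist(z,w))$ for large $j$. If $u\le h$ is psh, then $u-\epsilon\le h_j$ for large $j$, by upper semicontinuity and compactness. So $u\le\sup_jP(h_j)$, and the assertion follows.
\end{proof}

Let $h_s$ be equal to $\min(0,Q-s)$ on $K$ and to $0$ elsewhere. Put
$$u_s:=P(h_s),\qquad M(s):=\int_\Omega(\ddc u_s)^m.$$
The envelope (\ref{eq-V}) is $s+u_s$. Either $u_s\equiv0$, or $u_s<0$ everywhere. Hence $(\ddc u_s)^m$ is carried by $K\cap\{u_s=Q-s\}$. When $Q\equiv0$, we have $M(s)=s^m\Capa(K)$ for $s\ge0$.

\begin{lemma}\label{le-mass}
There is a number $c=c(K,Q)$ such that $M(c)=1$, $M(s)<1$ for $s<c$, and $M(s)>1$ for $s>c$.
\end{lemma}

\begin{proof}
The function $M$ is nondecreasing, and it is continuous because $|u_s-u_{s'}|\le|s-s'|$. It vanishes for $s\le\min Q$, and $M(s)\ge(s-\sup Q)^m\Capa(K)$ for large $s$. If $a:=s-\min Q>0$, then $h_{s+\epsilon}\le(1+\epsilon/a)h_s$. Hence $M(s+\epsilon)\ge(1+\epsilon/a)^mM(s)$, so $M$ is strictly increasing where it is positive.
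\end{proof}

\begin{lemma}\label{le-BW}
Fix $s\in\R$. Uniformly in $p\in\cP_k$ and on compact subsets of $\Omega$, we have
$$|p\circ F|\le e^{\ell_k(u_s+o(1))}\max\big\{\|p\|,\ e^{s\ell_k}\|p\|_{K,Q}\big\}.$$
\end{lemma}

\begin{proof}
Normalize the maximum to be $1$, and put $v:=\ell_k^{-1}\log|p\circ F|$. Choose $A$ with $A\rho\le h_s$, and $\eta>0$ so small that $K\subset\{\rho<-\eta\}$. For large $k$ we have $v\le\eta$ on $\{\rho\le-\eta\}$, by (\ref{eq-trivial}). Also $v\le Q-s$ on $K$. Consider the function equal to $\max(v-(A+1)\eta,A\rho)$ on $\{\rho<-\eta\}$ and to $A\rho$ elsewhere. It is psh and at most $h_s$. Thus $v\le u_s+(A+1)\eta$ on $\{\rho<-\eta\}$, and $\eta$ is arbitrarily small.
\end{proof}

\subsection{Spaces of concentrated holomorphic functions}

The next lemma follows from Berman's local holomorphic Morse inequality \cite{Be}, which we recall. Let $\varphi$ be smooth and strictly psh on $X$, let $dV$ be a volume form, and let $U\Subset X$ be open. Then every orthonormal system $(f_j)$ of holomorphic functions in $L^2(U,e^{-2\ell\varphi}dV)$ satisfies
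\begin{equation}\label{eq-morse}
\sum_j|f_j|^2e^{-2\ell\varphi}dV\le(1+o(1))\frac{\ell^m}{m!}(\ddc\varphi)^m
\end{equation}
uniformly on compact subsets of $U$, as $\ell\to\infty$.

\begin{lemma}\label{le-dim}
Let $v=P(h)$ with $h$ continuous. Let $S\subset U\Subset\Omega$, with $S$ compact and $U$ open, and let $\delta>0$. Let $W_k\subset\cO(\Omega)$ be finite-dimensional spaces whose elements satisfy
$$\sup_{U\setminus S}|f|e^{-\ell_kv}\le e^{-\delta\ell_k}\sup_U|f|e^{-\ell_kv}.$$
Then $\limsup_k d_k^{-1}\dim W_k\le\int_S(\ddc v)^m$.
\end{lemma}

\begin{proof}
Let $S'\subset U$ be a compact neighborhood of $S$, and $0<\eta<\delta/6$. Choose a smooth strictly psh $\varphi$ with $|\varphi-v|\le\eta$ on $\Omega$. For $f\in W_k$, the supremum over $U$ is attained on $S$. By the submean inequality on small balls, its square is at most $Ce^{2\eta\ell_k}\int_{S'}|f|^2e^{-2\ell_kv}dV$. Therefore
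$$\int_{U\setminus S'}|f|^2e^{-2\ell_k\varphi}dV\le Ce^{-\delta\ell_k}\int_{S'}|f|^2e^{-2\ell_k\varphi}dV.$$
Sum over an orthonormal basis of $W_k$ and use (\ref{eq-morse}). As $\ell_k^m/m!=d_k$, we get
$$\limsup_kd_k^{-1}\dim W_k\le\int_{S'}(\ddc\varphi)^m.$$
Now let $\eta\to0$, and then let $S'$ decrease to $S$.
\end{proof}

\begin{corollary}\label{cor-dim}
If $W_k\subset\cP_k$ are subspaces on which $\|p\|\le e^{s\ell_k}\|p\|_{K,Q}$, then
$$\limsup_kd_k^{-1}\dim W_k\le M(s).$$
In particular, $\liminf_k\ell_k^{-1}\log E_k(K,Q)\ge c(K,Q)$.
\end{corollary}

\begin{proof}
The map $p\mapsto p\circ F$ is injective on $W_k$. Let $\epsilon>0$, let $h\le h_{s+\epsilon}$ be a continuous obstacle, and put $v:=P(h)$. For $p\in W_k$,
$$\sup_K|p\circ F|e^{-\ell_kv}\ge e^{(s+\epsilon)\ell_k}\|p\|_{K,Q}\ge e^{\epsilon\ell_k}\|p\|.$$
Put $S:=K\cup\{v\le-\epsilon/3\}$, and fix a neighborhood $U\Subset\Omega$ of $S$. By (\ref{eq-trivial}), we have $|p\circ F|e^{-\ell_kv}\le e^{\epsilon\ell_k/2}\|p\|$ on $U\setminus S$ for large $k$. So Lemma \ref{le-dim} bounds the upper limit by the mass of $v$. By Lemma \ref{le-approx}(ii), it is at most $M(s+\epsilon)$, and we let $\epsilon\to0$.

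If $E_k(K,Q)\le e^{s\ell_k}$ for infinitely many $k$, take $W_k=\cP_k$ for these $k$ and $W_k=0$ otherwise. This gives $M(s)\ge1$, that is, $s\ge c(K,Q)$.
\end{proof}

\section{Polynomials vanishing on jets of submanifolds}

Let $r_n(k,L)$ be the least $r$ for which there are polynomial maps $\gamma_1,\dots,\gamma_r:\C^m\to\C^n$ with the following property: if $p\in\cP_k$ and every $p\circ\gamma_i$ vanishes to order $>L$ at $0$, then $p=0$. This number is nondecreasing in $k$, and is at most $1$ for $k\le0$. Here $\cP_k=0$ for $k<0$.

Each map imposes about $L^m/m!$ linear conditions. We show that almost none of them need be wasted.

\begin{proposition}\label{pro-jets}
Let $n>m$ and $0<\epsilon<1$. There is $r_0$ such that, for every fixed integer $r\ge r_0$ and all sufficiently large $L$,
\begin{equation}\label{eq-jets}
\frac{k^n}{n!}\le(1-\epsilon)\,r\,\frac{L^m}{m!}\quad\Longrightarrow\quad r_n(k,L)\le r.
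\end{equation}
\end{proposition}

We use Hirschowitz's m\'ethode d'Horace \cite{Hi}, with hypersurfaces whose degree grows with $k$. Their role is similar to that of the hypersurfaces with large Seshadri constant in \cite{Ito}.

\begin{lemma}\label{le-horace}
For integers $k,s\ge1$ we have
$$r_n(k,L)\le r_{n-1}(sk,L)+r_n(k-s^{n-1},L).$$
\end{lemma}

\begin{proof}
Define $\Gamma:\C^{n-1}\to\C^n$ by
$$\Gamma(w):=(w_1^s,\dots,w_{n-1}^s,\ w_1+\dots+w_{n-1}).$$
The ideal of its image is generated by an irreducible polynomial $H$. The polynomial $T\mapsto H(w_1^s,\dots,w_{n-1}^s,T)$ has the $s^{n-1}$ distinct roots $\sum_i\zeta_iw_i$, where $\zeta_i^s=1$. Hence $\deg H\ge s^{n-1}$.

Take families $(\gamma_i')$ and $(\gamma_j'')$ realizing the two terms on the right-hand side. After translating all the $\gamma_j''$ by the same vector, we can assume that $H(\gamma''_j(0))\ne0$ for every $j$. Suppose that $p\in\cP_k$ vanishes to order $>L$ along all $\Gamma\circ\gamma_i'$ and all $\gamma_j''$. Since $\deg(p\circ\Gamma)\le sk$, we get $p\circ\Gamma=0$. Thus $p=Hp'$ with $\deg p'\le k-s^{n-1}$. Then $p'$ vanishes to order $>L$ along all $\gamma_j''$, so $p'=0$.
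\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-jets}]
We use induction on $n$. Choose $\delta>0$ with $(1-\delta)^3>1-\epsilon$. There is $r'$ such that (\ref{eq-jets}) holds for large $L$ with $(n-1,\delta,r')$ in place of $(n,\epsilon,r)$. Indeed, if $n-1=m$ we take $r'=1$ and the identity map, and otherwise we use the induction hypothesis. Define $\kappa>0$ by
$$\frac{\kappa^{n-1}}{(n-1)!}=(1-\delta)\,r'\,\frac{L^m}{m!},$$
and put $B:=(1-\delta)\kappa^{n-1}$.

Fix $r$, and let $k_0$ be the largest integer satisfying the hypothesis of (\ref{eq-jets}). Then $\kappa/k_0\to\infty$ as $L\to\infty$. So for large $L$ and all $1\le k\le k_0$, the integer $s:=\lfloor\kappa/k\rfloor$ satisfies $s^{n-1}\ge B/k^{n-1}$. Lemma \ref{le-horace} gives
$$r_n(k,L)\le r'+r_n(k^+,L),\qquad k^+:=k-s^{n-1}.$$

Starting from $k_0$, we iterate $k\mapsto k^+$ until we reach an integer $\le0$. To count the steps, put $y=y(k):=k^n/(nB)$. Then $k^+\le k(1-1/(ny))$. If $k^+\ge1$, it follows that $y>1/n$ and
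$$y(k^+)\le ye^{-1/y}\le y-\frac y{y+1}\,\cdot$$
Thus every step except the last decreases $y$ by at least $1/(n+1)$, and by at least $1-\delta$ when $y\ge1/\delta$. The number of steps is therefore at most $y(k_0)/(1-\delta)+C$, with $C$ depending only on $n$ and $\delta$. By definition, $r'y(k_0)\le(1-\epsilon)r/(1-\delta)^2$. Consequently
$$r_n(k_0,L)\le\frac{1-\epsilon}{(1-\delta)^3}\,r+Cr'+1,$$
which is at most $r$ when $r$ is large.
\end{proof}

\section{Vandermonde determinants of typical maps}

This section contains the proofs of Theorems \ref{th-typical} and \ref{th-det}.

\subsection{Maps with large determinants}

\begin{proposition}\label{pro-large}
Let $U\Subset\Omega$ be a nonempty open set and $b>\Capa(U)^{-1/m}$. There is a neighborhood $\Omega'$ of $\overline\Omega$ such that for every large $k$, some holomorphic map $F_k:\Omega'\to\C^n$ satisfies
$$\sup_{\Omega'}|F_k|\le1,\qquad\log D_k(F_k,U)\ge-\frac m{m+1}\,b\,d_k\ell_k.$$
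\end{proposition}

We first concentrate Monge-Amp\`ere mass at finitely many logarithmic poles. This is in the spirit of the theorem of Nivoche and Poletsky \cite{Ni,Po}. The form we need has a direct proof. Fix $b'$ with $\Capa(U)^{-1/m}<b'<b$.

\begin{lemma}\label{le-poles}
There is a Stein open set $\Omega_1\Subset X$ containing $\overline\Omega$ with the following property. For every large integer $q$, there are a psh function $G\le0$ on $\Omega_1$, a set $Y$ of $q^m$ points, and disjoint coordinate polydiscs $z_a:\Delta_a\to\D^m$ in $U$, centered at the points $a\in Y$, such that
$$\log(2|z_a|)-qb'\le G\le\log|z_a|+O(1)\quad\text{on }\Delta_a.$$
\end{lemma}

\begin{proof}
Choose $b''<b'$ and a compact set $S\subset U$ with $(b'')^m\Capa(S)>1$. Let $h\ge-b''$ be a continuous obstacle supported in $U$ and equal to $-b''$ on $S$. Then $P(h)$ has mass $>1$, all of it in $U$. By Lemma \ref{le-approx}(i), there is a smooth strictly psh function $\psi$ on $X$ with
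$$-b'<\psi<0\ \text{ on }\overline\Omega,\qquad\int_U(\ddc\psi)^m>1.$$
Put $\Omega_1:=\{\psi<0,\ \rho<1\}$.

The torus $T:=\C^m/(\Z+i\Z)^m$ carries a very ample Hermitian line bundle whose Chern form $\omega_0$ is a constant multiple of $\ddc|w|^2$. By Bertini's theorem, $m$ general sections $\theta_1,\dots,\theta_m$ have exactly $\int_T\omega_0^m$ common zeros, all nondegenerate. Regard $g:=\frac12\log\sum_j|\theta_j|^2$ as a periodic function on $\C^m$. Then $\ddc g\ge-\omega_0$, and $g=\log|w-w_0|+O(1)$ near each pole $w_0$. After a translation and the addition of a constant, we have $g\le0$ everywhere, and $g>-C_0$ on the boundaries of the unit lattice cubes for some $C_0$.

Let $\epsilon>0$. Every point has a chart in which $\omega_0<\ddc\psi<(1+\epsilon)\omega_0$. Taking $\epsilon$ small, we can therefore find finitely many disjoint closed cubes $R_i\subset U$, each in such a chart, and smaller cubes $R_i'$ in their interiors, with $\sum_i\int_{R_i'}\omega_0^m>1$. Let $\tau_i\le0$ be a smooth function supported in the interior of $R_i$ and equal to $-C_0$ near $R_i'$. Let $R_{i,q}$ be the union of the cubes of the lattice $q^{-1/2}(\Z+i\Z)^m$ contained in $R_i'$. Define
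$$G:=\begin{cases}q\psi+g(\sqrt q\,w)&\text{on }R_{i,q},\\ q\psi+\max\{g(\sqrt q\,w),\tau_i\}&\text{on }R_i\setminus R_{i,q},\\ q\psi&\text{elsewhere.}\end{cases}$$
The definitions agree near $\partial R_{i,q}$ and near $\partial R_i$. For large $q$, both $q\psi+g(\sqrt q\,w)$ and $q\psi+\tau_i$ are psh on $R_i$. So $G$ is psh, and $G\le q\psi<0$ on $\Omega_1$.

The function $G$ has $q^m\sum_i\int_{R_{i,q}}\omega_0^m$ poles, which is more than $q^m$ for large $q$. Let $Y$ consist of $q^m$ of them. Take $z_a:=C_1\sqrt q\,(w-w(a))$ with a large constant $C_1$. On $\Delta_a$, the difference $G-q\psi-\log|z_a|$ is bounded independently of $q$. Since $\min_{\overline\Omega}\psi>-b'$, the stated bounds hold for large $q$.
\end{proof}

Fix a neighborhood $\Omega'\Subset\Omega_1$ of $\overline\Omega$.

\begin{lemma}\label{le-interp}
For $a\in Y$ and every multi-index $\beta$ there is $e_{a,\beta}\in\cO(\Omega_1)$ such that:

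(i) $e_{a,\beta}-z_a^\beta$ vanishes to order $>|\beta|$ at $a$, and $e_{a,\beta}$ vanishes to order $>|\beta|$ at the other points of $Y$;

(ii) $\sup_{\Omega'}|e_{a,\beta}|\le C_qe^{qb'|\beta|}$, with $C_q$ independent of $a$ and $\beta$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off function supported in $\Delta_a$ and equal to $1$ for $|z_a|\le1/2$. Then $G\ge-qb'$ on the support of $d\chi$. Put $j:=|\beta|+m$. We apply H\"ormander's estimate on $\Omega_1$ (see \cite[Chapter VIII]{De}), with the weight $2jG$ plus a fixed large multiple of the bounded function $\psi$. It gives a solution of $\bar\partial v=z_a^\beta\bar\partial\chi$ with
$$\int_{\Omega_1}|v|^2e^{-2jG}dV\le C_qe^{2jqb'}.$$
The function $v$ is holomorphic near $Y$, and the finiteness of the integral forces it to vanish to order $>|\beta|$ there. Put $e_{a,\beta}:=\chi z_a^\beta-v$. Property (ii) follows from $G\le0$ and the submean inequality.
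\end{proof}

\begin{proof}[End of the proof of Proposition \ref{pro-large}]
Choose $\epsilon>0$ with $(1+\epsilon)^{m+1}b'<b$, and fix a large $q$. Put
$$L:=\lceil(1+\epsilon)\ell_k/q\rceil,\qquad J:=\{(a,\beta):\ a\in Y,\ |\beta|\le L\}.$$
For $c=(c_{a,\beta})\in(\C^n)^J$, let $\gamma_a(z):=\sum_\beta c_{a,\beta}z^\beta$. Consider the matrix with rows indexed by $J$ and columns by $|\alpha|\le k$, whose entry is the coefficient of $z^\beta$ in $\gamma_a(z)^\alpha$. We have $q^mL^m/m!\ge(1+\epsilon)^mk^n/n!$. So for large $k$, Proposition \ref{pro-jets} with $r=q^m$ shows that this matrix has rank $d_k$ for some $c$.

Let $\Phi(c)$ be a minor of size $d_k$ that is not identically zero, and let $I\subset J$ be its set of rows. It is a polynomial with integer coefficients, homogeneous of degree
$$N_k:=\sum_{|\alpha|\le k}|\alpha|\le kd_k.$$
Give the variables $c_{a,\beta}$ the weight $|\beta|$. Then every monomial of $\Phi$ has the same weight $W:=\sum_{(a,\beta)\in I}|\beta|$, and
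\begin{equation}\label{eq-weight}
qW\le q\sum_{(a,\beta)\in J}|\beta|=\frac m{m+1}\,qL|J|=\Big(\frac m{m+1}(1+\epsilon)^{m+1}+o(1)\Big)d_k\ell_k.
\end{equation}

Put $F_x:=\sum_Jx_{a,\beta}e_{a,\beta}$. Here $x$ ranges over the polydisc in $(\C^n)^J$ on which each component of $x_{a,\beta}$ has modulus at most $(nC_q|J|)^{-1}e^{-qb'|\beta|}$. Then $|F_x|\le1$ on $\Omega'$. Let $c_{a,\beta}(x)$ be the coefficient of $z_a^\beta$ in the Taylor series of $F_x$ at $a$. By Lemma \ref{le-interp}(i), $c_{a,\beta}(x)-x_{a,\beta}$ is a linear combination of the $x_{a',\beta'}$ with $|\beta'|<|\beta|$. Hence
$$\Phi(c(x))=\Phi(x)+(\text{monomials of weight}<W).$$
In particular, some monomial of degree $N_k$ and weight $W$ occurs in $\Phi(c(x))$ with a nonzero integer coefficient. By Cauchy's inequality, there is $x$ in the polydisc with
\begin{equation}\label{eq-minor}
|\Phi(c(x))|\ge(nC_q|J|)^{-N_k}e^{-qb'W}.
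\end{equation}

Let $F_k:=F_x$. Consider $\det(F_k(y_{a,\beta})^\alpha)$ as a function of the points $y_{a,\beta}\in\Delta_a$, where $(a,\beta)\in I$. By multilinearity, $\Phi(c(x))$ is the coefficient of $\prod_Iz_a(y_{a,\beta})^\beta$ in its Taylor series. A second use of Cauchy's inequality gives $D_k(F_k,U)\ge|\Phi(c(x))|$. Finally, since $n>m$,
$$N_k\log(nC_q|J|)=O(kd_k\log k)=o(d_k\ell_k).$$
The proposition follows from (\ref{eq-weight}) and (\ref{eq-minor}).
\end{proof}

\subsection{From determinants to individual polynomials}

\begin{lemma}\label{le-gain}
Let $c:=\Capa(K)^{-1/m}$ and $\theta,\eta\ge0$. Suppose that for $k$ in an infinite set, there is a subspace of $\cP_k$ of dimension at least $\theta d_k$ on which $\|p\|_K\le e^{-(c+\eta)\ell_k}\|p\|$. Then, along this set,
$$\limsup\frac{\log D_k(K)}{d_k\ell_k}\le-\frac m{m+1}\,c-\theta\eta.$$
\end{lemma}

\begin{proof}
Let $(x_i)$ be a Fekete configuration. Consider the map $\cP_k\to\C^{d_k}$ given by $p\mapsto d_k^{-1/2}(p(F(x_i)))_i$, and write its singular values as $e^{-\ell_k\lambda_j}$. The image of $p$ has norm at most $\|p\|_K$. By (\ref{eq-trivial}), $\min_j\lambda_j\ge-o(1)$. By Corollary \ref{cor-dim}, for fixed $s>0$ at most $((s/c)^m+o(1))d_k$ of the $\lambda_j$ are $\le s$. By the min-max principle, at least $\theta d_k$ of them are $\ge c+\eta$. Fatou's lemma gives
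$$\liminf\frac1{d_k}\sum_j\lambda_j\ge\int_0^c\big(1-(s/c)^m\big)ds+\theta\eta=\frac m{m+1}\,c+\theta\eta.$$
It remains to note that $\log D_k(K)=\frac12d_k\log d_k-\ell_k\sum_j\lambda_j$.
\end{proof}

We say that $F$ has \emph{property (D)} if there is an increasing sequence of integers $k_j$, with $k_{j+1}/k_j\to1$, such that
\begin{equation}\label{eq-D}
\liminf_{j\to\infty}\frac{\log D_{k_j}(F,U)}{d_{k_j}\ell_{k_j}}\ge-\frac m{m+1}\Capa(U)^{-1/m}
\end{equation}
for every nonempty open set $U\Subset\Omega$. Capacity is continuous along increasing unions. So it suffices to check (\ref{eq-D}) for countably many $U$, namely the finite unions of members of a countable basis.

\begin{lemma}\label{le-key}
Assume (D), and let $\psi\in\cE$. Suppose that for $k$ in an infinite set there are $p_k\in\cP_k$ with $\|p_k\|=1$ and
$$\limsup_k\ \sup_S\ \ell_k^{-1}\log|p_k\circ F|\le\sup_S\psi$$
for every compact $S\subset\Omega$. Then $\int_\Omega(\ddc\psi)^m\le1$.
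\end{lemma}

\begin{proof}
Suppose that $\psi$ has mass $M>1$. Choose $t>0$ such that $\psi<-t$ on the support of $(\ddc\psi)^m$. The function $\max(\psi,-t)$ also has mass $M$. By the plurifine locality of the Monge-Amp\`ere operator, this mass is carried by $\{\psi\le-t\}$. So for $t'<t$ close to $t$, the open set $\{\psi<-t'\}$ has capacity at least $Mt^{-m}>(t')^{-m}$.

This open set contains a compact set $S$ of capacity $>(t')^{-m}$. The capacity of the closed $\delta$-neighborhood of $S$ is a monotone function of $\delta$. Let $K$ be this neighborhood for a small continuity point $\delta>0$. Then
$$K\subset\{\psi<-t'\},\qquad\Capa({\rm int}\,K)=\Capa(K),\qquad c:=\Capa(K)^{-1/m}<t'.$$
Put $\eta:=(t'-c)/3$. For large $k$ in our set, $\|p_k\|_K\le e^{-(c+2\eta)\ell_k}$.

Choose $\epsilon>0$ with $(1+2\epsilon)^{n/m}(c+\eta)<c+2\eta$. For large $k$, the sequence $(k_j)$ has a term $k'$ with $(1+\epsilon)k\le k'\le(1+2\epsilon)k$. The subspace $p_k\cP_{k'-k}$ of $\cP_{k'}$ has dimension at least $\theta d_{k'}$, where $\theta:=(\epsilon/(1+2\epsilon))^n$. Gelfond's inequality \cite[Section 1.6]{BG} states that $\|p\|\,\|p'\|\le C^{\deg(pp')}\|pp'\|$, with $C$ depending only on $n$. We combine it with (\ref{eq-trivial}) and with $\ell_{k'}\le(1+2\epsilon)^{n/m}\ell_k$. For $p'\in\cP_{k'-k}$ and large $k$, this gives
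$$\|p_kp'\|_K\le e^{-(c+2\eta)\ell_k}e^{O(k)}\|p_kp'\|\le e^{-(c+\eta)\ell_{k'}}\|p_kp'\|.$$
Since $\theta\eta>0$, Lemma \ref{le-gain} applied to the degrees $k'$ contradicts (\ref{eq-D}) for $U={\rm int}\,K$.
\end{proof}

\begin{proposition}\label{pro-D}
If $F$ has property (D), then $\ell_k^{-1}\log E_k(K,Q)\to c(K,Q)$ for every $(K,Q)$. In particular, $F$ is typical.
\end{proposition}

\begin{proof}
The lower bound is in Corollary \ref{cor-dim}. Suppose that $E_k(K,Q)>e^{s\ell_k}$ for infinitely many $k$. For these $k$ there is $p_k$ with $\|p_k\|=1$ and $\|p_k\|_{K,Q}\le e^{-s\ell_k}$. By Lemma \ref{le-BW}, we can apply Lemma \ref{le-key} to $\psi=u_s$. Thus $M(s)\le1$, that is, $s\le c(K,Q)$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th-det}]
The two inequalities are Corollary \ref{cor-dim} and Lemma \ref{le-gain} with $\theta=0$.

Let $F$ be typical. Order the monomials by degree, and let $\Delta_j$ be the maximal modulus on $K^j$ of the determinant formed with the first $j$ monomials. Fix a maximizing configuration and add a variable point. The new determinant, divided by the old one, is a function $p\circ F$ of that point. The $(j+1)$-th monomial occurs in $p$ with coefficient $1$, so $\|p\|\ge1$. Hence $\Delta_{j+1}\ge\Delta_j/E_i(K)$, where $i$ is the degree of that monomial. It follows that
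$$\log D_k(K)\ge-\sum_{i=1}^k(d_i-d_{i-1})\log E_i(K)=-\Big(\frac m{m+1}\Capa(K)^{-1/m}+o(1)\Big)d_k\ell_k.$$
This proves the second equality. It also gives (D), by exhausting $U$ with compact sets. The first equality now follows from Proposition \ref{pro-D}.
\end{proof}

\subsection{Almost every map is typical}

\begin{lemma}\label{le-gauss}
Let $f$ be a Gaussian map. Let $\Psi$ be a homogeneous polynomial of degree $N\ge1$ in the values of a map at finitely many points of $\Omega$. Let $f_0$ be a map with components in $\cH$ and Hilbert norm at most $1$. Then, for $t>0$,
$$\mathbb P\big\{|\Psi(f)|<t^N|\Psi(f_0)|\big\}\le CNt,$$
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The variable $\Psi(f)$ is a polynomial in a finite-dimensional Gaussian vector. The inequality of Carbery and Wright \cite[Theorem 8]{CW} gives the assertion with $(\mathbb E|\Psi(f)|^2)^{1/2}$ in place of $|\Psi(f_0)|$. So it is enough to show that $\mathbb E|\Psi(f)|^2\ge|\Psi(f_0)|^2$.

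By passing to the limit, we can work with finitely many $\varphi_j$. Write $\Psi=\sum_{|\nu|=N}a_\nu\xi^\nu$ in the scalar coordinates $\xi$. Then $\mathbb E|\Psi|^2\ge\sum\nu!\,|a_\nu|^2$. This is an equality in the complex case, and it follows in the real case by projecting to the Hermite polynomials of degree $N$. By the Cauchy-Schwarz inequality, the last sum is at least $N!\,|\Psi(f_0)|^2$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th-typical}]
In each case we check (D). We can fix $U$ and a rational number $b>\Capa(U)^{-1/m}$, since only countably many such pairs are needed.

(i) Take $F_k$ from Proposition \ref{pro-large}. By the closed graph theorem, the restriction $H^\infty(\Omega')\to\cH$ is bounded. So the Hilbert norms of the $F_k$ are bounded by a constant $C$. Choose points $x_i\in U$ for which $\Psi_k(F):=\det(F(x_i)^\alpha)$ satisfies $|\Psi_k(F_k)|\ge D_k(F_k,U)/2$. This polynomial is homogeneous of degree $N_k=O(k^{n+1})$. Apply Lemma \ref{le-gauss} with $t=k^{-n-3}$. By the Borel-Cantelli lemma, almost surely
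$$D_k(F,U)\ge\tfrac12(Ck^{n+3})^{-N_k}D_k(F_k,U)=e^{-o(d_k\ell_k)}D_k(F_k,U)$$
for large $k$. This gives (\ref{eq-D}).

(ii) Take $F_k$ and $\Psi_k$ as in (i), but for an open set $U'\Subset U$ with $b>\Capa(U')^{-1/m}$. Write $F_k=(g_k,f_k)$ with values in $\C^m\times\C^{n-m}$, and put $\iota(z):=(z,0)$. The polynomial $t\mapsto\Psi_k(\iota+tF_k)$ has leading coefficient $\Psi_k(F_k)$. So, given $\tau>0$, there is $t$ with $|t|=\tau$ and
$$|\Psi_k(\iota+tF_k)|\ge\tau^{N_k}|\Psi_k(F_k)|.$$
If $\tau$ is small, independently of $k$, the map $\phi:={\rm id}+tg_k$ sends $U'$ into $U$ and has a holomorphic inverse on a fixed neighborhood of $\overline\Omega$. The points $(\iota+tF_k)(x_i)$ then lie on the graph of $tf_k\circ\phi^{-1}$, above the points $\phi(x_i)\in U$. The maps $tf_k\circ\phi^{-1}$ have bounded Hilbert norms. The Vandermonde determinant of the graph of $f$ above the points $\phi(x_i)$ is homogeneous in $f$, of degree at most $N_k$. We conclude as in (i).

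(iii) Let $k$ run through the integers $k_j=\lfloor e^{\sqrt j}\rfloor$, for large $j$. By Theorem \ref{th-det}, we can choose the points $x_i\in U$ so that $\log|\Psi_k(F_1)|\ge-\frac m{m+1}bd_k\ell_k$. The polynomial $\Psi_k(F_0+tF_1)/\Psi_k(F_1)$ is monic of degree $N_k$ in $t$. Put $\eta_k:=k^{1/(2m)}$. The set $T_k$ on which this polynomial has modulus at most $e^{-\eta_kN_k}$ has logarithmic capacity $e^{-\eta_k}$. We have $\sum_j1/\eta_{k_j}<\infty$. So $\limsup_jT_{k_j}$ is polar, by the subadditivity property \cite[Theorem 5.1.4]{Ra} applied in each disc. As $\eta_kN_k=o(d_k\ell_k)$, the required lower bound holds for all other $t$.
\end{proof}

\section{Asymptotics of Bergman kernel functions}

Let $F$ be typical. Theorem \ref{th-det} and Lemma \ref{le-BW}, with $s=c(K,Q)$, give the Bernstein-Walsh inequality
\begin{equation}\label{eq-BW}
|p\circ F|\le e^{\ell_k(V_{K,Q}+o(1))}\|p\|_{K,Q},
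\end{equation}
uniformly in $p\in\cP_k$ and on compact subsets of $\Omega$. Also, $p\mapsto p\circ F$ is injective.

\subsection{Equidistribution}

As in \cite{BBW}, we vary the weight. The argument below also applies along any subsequence of degrees.

\begin{proof}[Proof of Theorem \ref{th-equi}]
Put $c:=c(K,Q)$ and $u:=V_{K,Q}-c$. Let $\chi\ge0$ be continuous on $K$, let $t>0$, and put $Q_t:=Q-t\chi$. Choose the orthonormal basis $(p_j)$ so that it is also orthogonal for the weight $Q_t$, and write
$$\int|p_j\circ F|^2e^{-2\ell_kQ_t}d\mu_k=e^{2\ell_k\lambda_j},\qquad0\le\lambda_j\le t\max\chi.$$
By Jensen's inequality,
\begin{equation}\label{eq-jensen}
t\int\chi B_k\,d\mu_k\le\sum_j\lambda_j.
\end{equation}

Let $h$ be the obstacle equal to $\min(0,Q_t-c)$ on $K$ and to $0$ elsewhere, and put $w_t:=P(h)$. Let $v:=P(h')$ for a continuous obstacle $h'\le h$. Then $v\le w_t\le u$.

Fix $0<s'<s$, and let $W_k$ be the span of the $p_j$ with $\lambda_j\ge s$. For $p\in W_k$, the Bernstein-Markov property gives $\|p\|_{K,Q_t}\ge e^{\ell_k(s-o(1))}\|p\|_{K,Q}$. Since $v+c\le Q_t$ on $K$, we obtain
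$$\sup_K|p\circ F|e^{-\ell_k(v+c)}\ge e^{\ell_k(s-o(1))}\|p\|_{K,Q}.$$
The set $S:=\{u-v\ge s'\}$ is compact in $\Omega$. Fix a neighborhood $U\Subset\Omega$ of $S\cup K$. By (\ref{eq-BW}),
$$\sup_{U\setminus S}|p\circ F|e^{-\ell_k(v+c)}\le e^{\ell_k(s'+o(1))}\|p\|_{K,Q}.$$
So Lemma \ref{le-dim} applies. Letting $s'\nearrow s$, we get
$$\limsup_kd_k^{-1}\#\{j:\lambda_j\ge s\}\le\int_{\{u-v\ge s\}}(\ddc v)^m.$$
The $\lambda_j$ are bounded, so we can integrate in $s$:
$$\limsup_kd_k^{-1}\sum_j\lambda_j\le\int(u-v)(\ddc v)^m.$$

Now take $v=v_j\nearrow w_t$ as in Lemma \ref{le-approx}(ii). The measures $(\ddc v_j)^m$ are supported in a fixed compact set and converge to $(\ddc w_t)^m$. For $j\ge i$, the function $u-v_j$ is at most the upper semicontinuous function $u-v_i$. Letting $j\to\infty$ and then $i\to\infty$ yields
$$\limsup_kd_k^{-1}\sum_j\lambda_j\le\int(u-w_t)(\ddc w_t)^m\le t\int\chi\,(\ddc w_t)^m.$$
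The last inequality holds because $w_t=Q_t-c$ and $u\le Q-c$ almost everywhere for $(\ddc w_t)^m$.

As $t\to0$, the functions $w_t$ converge uniformly to $u$. Together with (\ref{eq-jensen}), this gives
$$\limsup_kd_k^{-1}\int\chi B_k\,d\mu_k\le\int\chi\,d\mu_{K,Q}.$$
Hence every limit point of the probability measures $d_k^{-1}B_k\mu_k$ is at most $\mu_{K,Q}$, and so is equal to it.

Finally, let $\nu_k$ be the normalized counting measure of a Fekete configuration. Its weighted Lagrange polynomials are bounded by $1$ on $K$. Therefore
\begin{equation}\label{eq-fekete}
\|p\|_{K,Q}^2\le d_k^2\int|p\circ F|^2e^{-2\ell_kQ}d\nu_k,
\end{equation}
and $(\nu_k)$ is Bernstein-Markov. Its Bergman kernel function equals $d_k$ at each of the $d_k$ nodes. So $\nu_k=d_k^{-1}B_k\nu_k\to\mu_{K,Q}$.
\end{proof}

\begin{lemma}\label{le-BM}
Let $F$ be typical. Suppose that $Q$ is continuous and $V_{K,Q}\le Q$ on $K$. Suppose also that, for some $\tau>0$, we have $\mu(\B(x,r))\ge r^\tau$ for all $x\in K$ and all small $r$. Then $\mu$ is Bernstein-Markov for $(K,Q)$.
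\end{lemma}

\begin{proof}
Given $\epsilon>0$, choose $r>0$ such that for every $x\in K$ we have $V_{K,Q}\le Q(x)+\epsilon$ on $\B(x,r)$, and $Q\le Q(x)+\epsilon$ on $K\cap\B(x,r)$. Let $f=p\circ F$, and let $x$ be a point where $\|p\|_{K,Q}$ is attained. For large $k$, (\ref{eq-BW}) gives $|f|\le e^{2\epsilon\ell_k}|f(x)|$ on $\B(x,r)$. By Cauchy's inequality, $|f|\ge|f(x)|/2$ on $\B(x,e^{-3\epsilon\ell_k})$. Integrating over this ball gives the result.
\end{proof}

The condition on $V_{K,Q}$ holds for locally regular sets. By \cite[Theorem 1.2]{MV}, these include the generic nondegenerate $\mathcal C^5$ piecewise-smooth submanifolds of a domain in $\C^m$.

\subsection{Growth on totally real submanifolds}

\begin{proof}[Proof of Theorem \ref{th-real}]
Choose $f_k=p\circ F$ with $p\in\cP_k$, and $x_k\in K$, such that
$$\sup_K|f_k|=|f_k(x_k)|=1,\qquad\int|f_k|^2d\mu=1/\sup_KB_k.$$

(i) The lower bound holds because $\int B_kd\mu=d_k$. By (\ref{eq-BW}), the psh functions $\ell_k^{-1}\log|f_k|$ are uniformly bounded above near $K$, and they are nonpositive on $K$. In suitable local holomorphic coordinates, $K$ is $\R^m$. The two-constants theorem on half-discs, applied to one variable at a time, gives $|f_k|\le e^{C\ell_k\dist(\cdot,K)}$ near $K$. By Cauchy's inequality, $|df_k|\le C\ell_k$ on $K$. So $|f_k|\ge1/2$ on a ball in $K$ of radius $1/(C\ell_k)$. Hence $\sup_KB_k\le C\ell_k^m=C\,m!\,d_k$.

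(ii) We recall some facts from \cite{GS,LS}. The map $(x,\xi)\mapsto\exp_x(i\xi)$ identifies $\Omega$ with $\{|\xi|<\tau\}\subset TK$. The function $\sigma:=|\xi|$ is psh, and $(\ddc\sigma)^m=0$ off $K$. The function $\sigma^2$ is real analytic, and $\pi\ddc\sigma^2$ is the canonical symplectic form. So the relative extremal function of $K$ is $\sigma/\tau-1$. Let $\omega_m$ be the volume of the unit ball in $\R^m$. By Stokes' formula,
$$\tau^m\Capa(K)=\int_\Omega(\ddc\sigma)^m=(2\tau)^{-m}\int_\Omega(\ddc\sigma^2)^m=\frac{m!\,\omega_m\vol(K)}{(2\pi)^m}\,\cdot$$
Consequently $\ell_kV_K=\Lambda_k\sigma$, where $\Lambda_k$ is given by Weyl's formula
$$(2\pi)^{-m}\omega_m\vol(K)\Lambda_k^m=d_k.$$

We apply (\ref{eq-BW}) on $\{\sigma=\tau/2\}$, and use the maximality of $\sigma$ off $K$. This gives
$$\log|f_k|\le(1+o(1))\Lambda_k\sigma\quad\text{on }\{\sigma\le\tau/2\}.$$
Now we rescale, as in Lubinsky's approach to universality \cite{Lu}. Put $g_k(w):=f_k(\exp_{x_k}(w/\Lambda_k))$, using complexified normal coordinates. In these coordinates $\sigma^2=|{\rm Im}\,w|^2+O(|w|^3)$. So every subsequence of $(g_k)$ has a further subsequence converging to an entire function $g$ with $|g(0)|=1$ and $|g(w)|\le e^{|{\rm Im}\,w|}$. Along it, Fatou's lemma gives
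$$\int_{\R^m}|g|^2\le\liminf\frac{\Lambda_k^m\vol(K)}{\sup_KB_k}<\infty.$$
By the Paley-Wiener theorem, the spectrum of $g$ lies in the unit ball. Hence $1\le(2\pi)^{-m}\omega_m\int|g|^2$. It follows that $\limsup d_k^{-1}\sup_KB_k\le1$. Since $d_k^{-1}B_k$ is nonnegative and has mean $1$, both assertions follow.
\end{proof}

The next observation, in the spirit of the examples in \cite{BBLT}, shows that exceptional maps cannot be avoided.

\begin{proposition}\label{pro-baire}
Let $\Omega=\D$, let $\mu$ be the normalized arc length on $K=\{|z|=1/2\}$, and let $(A_k)$ be any sequence of positive numbers. For $F$ in a residual subset of $\cO(\D)^n$, we have $\sup_KB_k>A_k$ for infinitely many $k$.
\end{proposition}

\begin{proof}
Let $\mathcal U_j$ be the set of $F$ such that $\sup_K|p\circ F|^2>A_k\int|p\circ F|^2d\mu$ for some $k\ge j$ and some $p\in\cP_k$. This set is open, and it suffices to show that it is dense.

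Let $F_0$ be a polynomial map, and let $p\neq0$ be a polynomial of least degree with $p\circ F_0=0$. Then $g:=(\partial_ip)\circ F_0\not\equiv0$ for some $i$. Fix $k\ge\max(j,\deg p)$, and $z_0\in K$ with $g(z_0)\ne0$. For $\varphi:=(z+z_0)^N$ and $N$ large, we have $\sup_K|\varphi g|^2>A_k\int|\varphi g|^2d\mu$. If $e_i$ is the $i$-th basis vector, then $t^{-1}p\circ(F_0+t\varphi e_i)\to\varphi g$ as $t\to0$. So $F_0+t\varphi e_i\in\mathcal U_j$ for small $t\ne0$.
\end{proof}

\section{Zeros of random polynomials}\label{sec-zeros}

\begin{proof}[Proof of Theorem \ref{th-zeros}]
Put $v_k:=(2\ell_k)^{-1}\log\tilde B_k$. By (\ref{eq-BW}) and the Bernstein-Markov property, $v_k\le V_{K,Q}+o(1)$ on compact sets. Also $\sup_K(v_k-Q)\ge0$. Hence $(v_k)$ is relatively compact in $L^1_{\rm loc}(\Omega)$, and every psh limit $v$ satisfies $v\le V_{K,Q}$.

We work along a subsequence converging to $v$. Suppose that $v(z_0)<b<V_{K,Q}(z_0)$ for some $z_0$ and $b$. Choose a closed ball $B$ centered at $z_0$ on which $v<b$. By Hartogs' lemma, $v_k\le b$ on $B$ for large $k$. Hence $|p\circ F|\le e^{b\ell_k}\|p\|_{K,Q}$ on $B$ for every $p\in\cP_k$.

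Put $K':=K\cup B$. Let $Q'$ be equal to $Q$ on $K\setminus B$, to $\min(Q,b)$ on $K\cap B$, and to $b$ on $B\setminus K$. This weight is lower semicontinuous, and $\|p\|_{K',Q'}=\|p\|_{K,Q}$ for large $k$ in our subsequence. By Theorem \ref{th-det}, $c(K',Q')=c(K,Q)$.

By (\ref{eq-fekete}), the Fekete measures $\nu_k$ of $(K,Q)$ are also Bernstein-Markov for $(K',Q')$. The identity $d_k^{-1}B_k\nu_k=\nu_k$ holds for any weight. So Theorem \ref{th-equi} gives $\mu_{K',Q'}=\mu_{K,Q}$. By uniqueness in $\cE$, we get $V_{K',Q'}=V_{K,Q}$. This is impossible, since $V_{K',Q'}(z_0)\le b$. Hence $v=V_{K,Q}$.

For the random polynomial $p$ and each $z\in\Omega$, the variable $p(F(z))/\tilde B_k(z)^{1/2}$ is a standard complex Gaussian. So for every $S\Subset\Omega$,
$$\mathbb E\int_S\big|\ell_k^{-1}\log|p\circ F|-v_k\big|^2dV\le C\ell_k^{-2}.$$
The right-hand side is summable. Thus $\ell_k^{-1}\log|p\circ F|\to V_{K,Q}$ in $L^1_{\rm loc}$ almost surely. The Poincar\'e-Lelong formula finishes the proof.
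\end{proof}

\begin{proof}[Proof of Theorem \ref{th-bezout}]
Here $\ell_k=d_k$. By linear algebra, we can prescribe $d_k-1$ zeros. Conversely, let $p_k$ have the largest number $Z_k$ of zeros in $S$, with $\|p_k\|=1$. Since $F$ is typical, no subsequence of $d_k^{-1}\log|p_k\circ F|$ tends locally uniformly to $-\infty$. By (\ref{eq-trivial}), we can pass to a subsequence which realizes $\limsup Z_k/d_k$ and converges in $L^1_{\rm loc}$ to a subharmonic function $v\le0$.

The measure $\nu:=(\ddc v)|_S$ has mass at least $\limsup Z_k/d_k$. By the Riesz decomposition, $v$ is at most the nonpositive Green potential $G_\nu$ of $\nu$ in $\Omega$. The function $\psi:=\max(G_\nu,-1)$ belongs to $\cE$ and has the same mass as $\nu$. The map $F$ has property (D), as shown in the proof of Theorem \ref{th-det}. By Hartogs' lemma, Lemma \ref{le-key} applies to $\psi$. So this mass is at most $1$.
\end{proof}

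\end{document}
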